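\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\win}{\mathrm{win}}
\newcommand{\van}{\mathrm{van}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\cS}{\mathcal S}

\title{Polynomially Low Error PCPs with $(\log\log n)^{6/7+o(1)}$ Queries\\ via Reusable Provers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a PCP for NP with $O(\log n)$ random coins, perfect completeness and soundness error $1/n$ that makes $(\log\log n)^{6/7+o(1)}$ queries over a polynomial-size alphabet. The best published construction, by Dinur, Harsha and Kindler, makes more than $(\log\log n)^3$ queries. For error $2^{-\log n/(\log\log n)^3}$ we need only $O(\sqrt{\log\log n})$ queries. The sliding scale conjecture, which asks for a constant number, remains open.

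The main ingredient is a low degree test on a tree of nested subspaces. It shrinks the logarithm of the instance size by a factor of about $2^h$ using $O(h)$ provers, and all but two of these provers can be used again in every later composition step.
\end{abstract}

\section{Introduction}

A probabilistically checkable proof (PCP) can be verified by reading a few of its symbols.

\begin{definition}[PCP verifier]
A PCP verifier for a language is a polynomial-time algorithm that uses its input and its random coins to choose $q$ positions in a proof over an alphabet $\Sigma$, and a predicate to apply to the symbols found there. It has \emph{perfect completeness} if every input in the language has a proof that is always accepted. It has \emph{soundness error} $\delta$ if, on every other input, no proof is accepted with probability above $\delta$.
\end{definition}

The PCP theorem \cite{AS98,ALMSS} gives NP a verifier with $O(\log n)$ coins and constant $q$, $|\Sigma|$ and $\delta<1$. Repeating it along an expander walk brings the error down to $1/n$, at the price of $\Theta(\log n)$ queries. Bellare, Goldwasser, Lund and Russell conjectured that one can pay in alphabet size instead.

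\begin{conjecture}[Sliding Scale Conjecture \cite{BGLR}]
For every $\delta\ge 1/\poly(n)$, NP has PCP verifiers with $O(\log n)$ coins, perfect completeness, soundness error $\delta$, alphabet size $\poly(1/\delta)$ and $O(1)$ queries.
\end{conjecture}

Following Raz and Safra \cite{RS} and Arora and Sudan \cite{AS03}, Dinur et al.\ \cite{DFKRS} proved this for $\delta\ge2^{-(\log n)^{1-\eps}}$, for every fixed $\eps>0$. Dinur, Harsha and Kindler \cite{DHK} obtained error $n^{-1/\poly\log\log n}$ with $O(\log\log n/\log\log\log n)$ queries. By repetition they obtained error $1/\poly(n)$ with $\poly\log\log n$ queries, where their parameters give an exponent above $3$. To our knowledge this is still the best published bound; see, e.g., \cite{AHL}. We bring the exponent below $1$.

\begin{maintheorem}\label{thm:main}
Every language in NP has a PCP verifier with $O(\log n)$ coins, perfect completeness and soundness error $1/n$ that makes $(\log\log n)^{6/7+o(1)}$ queries over an alphabet of size at most $n$. With $(\log\log n)^{7/8}$ queries, the alphabet size can be taken to be $n^{1/(\log\log n)^{1/100}}$.
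\end{maintheorem}

Equivalently, constraint satisfaction problems of size $N$ and arity $(\log\log N)^{6/7+o(1)}$ are NP-hard to approximate within a factor $N^{\Omega(1)}$, even on satisfiable instances. For slightly larger error we get a smaller exponent.

\begin{theorem}\label{thm:sqrt}
Let $\delta=\delta(n)$ be computable in time $\poly(n)$, with $\sqrt{\log n}\le\log(1/\delta)\le\log n/(\log\log n)^3$. Every language in NP has a PCP verifier with $O(\log n)$ coins, perfect completeness, soundness error $\delta$, alphabet size $\poly(1/\delta)$ and $O(\sqrt{\log\log n})$ queries.
\end{theorem}

\subsection*{PCP Composition and Reusable Provers}

Composition \cite{AS98} replaces a large decision predicate by a smaller one. A step based on $m$-variate polynomials divides the logarithm of the predicate size by about $m$, and spends $m\log(1/\delta)$ coins. At polynomially small error we can only afford constant $m$, which suggests $\log\log n$ steps, each with provers of its own. A calculation of this kind shows that the parameters of \cite{DHK} are optimal for their composition scheme \cite[\S5.3]{DHK}.

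A prover normally cannot serve in two steps. Soundness of the first step requires him not to know some random choice, while the statement checked in the second step depends on that choice. Our low degree test avoids the conflict. It restricts polynomials to a binary tree of nested subspaces of height $h$, and the statements passed to the next step depend only on the leaves. Each \emph{flag prover} sees half of the leaves and misses one level of the tree. He knows the next statements for his own leaves, so he can keep serving.

\subsection*{Proof Overview}

One round of the test divides the logarithm of the size by about $2^h$. It uses $O(h)$ flag provers and two provers that cannot be reused. So $L\approx(\log\log n)/h$ rounds need $O(L+h)$ provers, and $h=\sqrt{\log\log n}$ leads to Theorem~\ref{thm:sqrt}.

For Main Theorem~\ref{thm:main}, the number of coins must be within a constant factor of $\log(1/\delta)$. There are two losses to remove. First, a cheater needs to be lucky in only one of the $L$ rounds. We therefore run $4L$ rounds and compose along all suitable subsequences of length $L$ at once, so that he must be lucky in a constant fraction of them. Second, a round spends about $h^5$ coins per bit of soundness. We therefore run about $h^5$ copies with recycled randomness. Each copy has its own flag provers, but the other provers are shared by all copies. This makes about $L+h^6$ provers, and we take $h=(\log\log n)^{1/7}$.

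\subsection*{Further Background}

The repeated restriction of polynomials to low-dimensional subspaces comes from \cite{DFKRS,DHK}. Subfields were used to save randomness in low degree tests by Moshkovitz and Raz \cite{MR}. Moshkovitz \cite{Mos} proposed attacking the conjecture through parallel repetition of low degree tests. Lemma~\ref{lem:one} follows the local-to-global analyses of \cite{IKW,BDL}. Our chain-rule and spectral arguments are in the tradition of parallel repetition \cite{Raz,DS}. Lemma~\ref{lem:lift} uses the density-restoring idea of lifting theorems \cite{GLMWZ,GPW}, and the search for a long path of good rounds follows the depth-robust graphs of \cite{EGS}. Recent PCP constructions such as \cite{BMV,ABSSW} concern constant soundness error.

\subsection*{Further Discussion}

We do not prove the Sliding Scale Conjecture, and we do not claim that $6/7$ is optimal. Removing the overhead $h^5$ would give exponent $1/2$ at error $1/n$. Going lower appears to need a different idea, since our rounds cost two new provers each and a tree served by $t$ provers has at most $2^t$ leaves.

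\subsection*{Organization}

Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:test} defines games and the flag test, and states the soundness of the test. Section~\ref{sec:comp} proves the composition theorem, and Section~\ref{sec:main} derives the main results. The flag test is analyzed in Section~\ref{sec:analysis}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Logarithms are binary and $n$ is large. A quantity is \emph{negligible} if it is at most $\exp(O((\log\log n)^{0.9}))$. For a tuple $z$ we write $z_S$ and $z_{<i}$ for subtuples, and $\bar S$ is the complement of $S$.

We use two standard facts. First, on every finite set and for every $\mu\ge1$ there is an explicit regular multigraph of degree $2^{O(\mu)}$ with second normalized singular value at most $2^{-\mu}$. For $a\le\mu$, a random walk on it visits prescribed sets of density $2^{-a}$ at $m$ prescribed steps with probability at most $2^{(1-a)m}$ \cite{HLW}. Second (the Johnson bound), if the pairwise intersections in a family of events have probability at most $\eta$, then for $\tau\ge2\sqrt\eta$ at most $2/\tau$ of the events have probability $\tau$ or more.

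\subsection{Polynomials and Subspaces}

Throughout, $\F$ is a field of size $2^\lambda$ with $\lambda\ge(\log n)^{1/3}$. Let $U$ be an affine space of negligible dimension over an extension $\K$ of $\F$. A \emph{polynomial map} on $U$ is a tuple of at most $|\F|^{1/100}$ polynomials in the $\F$-coordinates of $U$, each of total degree at most $|\F|^{1/2}$.

\begin{fact}\label{fact:vanish}
A nonzero polynomial map on $U$ vanishes
\begin{enumerate}
\item at a random point with probability at most $|\F|^{-1/2}$;
\item on a random $m$-element set, whose distribution is invariant under the affine group of $U$, with probability at most $1/m$;
\item on a random $\K$-subspace of dimension $\dim z+2$ containing a fixed subspace $z$ with probability $O(1/|\K|)$.
\end{enumerate}
\end{fact}
\begin{proof}
The first item is the Schwartz--Zippel lemma. The second follows from Chebyshev's inequality, since the group is 2-transitive. For the third, apply Chebyshev's inequality to the subspaces of dimension $\dim z+1$ containing $z$. The map is nonzero on a third of them, and the random subspace contains $|\K|+1$ of them, 2-transitively.
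\end{proof}

\begin{fact}\label{fact:incl}
Among the affine subspaces of $U$ that contain a fixed, possibly empty, subspace, the inclusion graph between two different dimensions has second singular value at most $|\K|^{-1/3}$.
\end{fact}
\begin{proof}
It suffices to treat consecutive dimensions. Let $W_a$ be the up-down walk on subspaces of dimension $a$. It is within $O(1/|\K|)$ in norm of the walk that first picks a hyperplane $w$ of the current subspace and then goes up and down through subspaces containing $w$. For fixed $w$, the latter is the point-line walk of a projective space. So the second eigenvalue of $W_a$ exceeds that of the down-up walk, which is that of $W_{a-1}$, by $O(1/|\K|)$. In the lowest dimension it is at most $1/|\K|$.
\end{proof}

\begin{theorem}[{Friedl and Sudan \cite[Theorem 7]{FS}}]\label{thm:FS}
There is a constant $C$ such that the following holds when $|\F|\ge Cd$. Let $g:\F^m\to\F$, and let $P_{x,y}$ be univariate polynomials of degree at most $d$ with $\Pr_{x,y,t}[P_{x,y}(t)\ne g(x+ty)]=\eta\le1/10$. Then $g$ is $2\eta$-close to a polynomial of degree at most $d$.
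\end{theorem}

\subsection{Pointwise Information}

A \emph{variable} is a function on a probability space. Our spaces have $\poly(n)$ points, and tuples have a negligible number $N$ of coordinates. Let $H(f)$ be the \emph{random} quantity $\log(1/p)$, where $p$ is the probability of the observed value of $f$. Put $H(f|g)=H(f,g)-H(g)$. When $f$ ranges, given $g$, over a known set of size $K$, its \emph{deficiency} is
\[D(f|g)=\log K-H(f|g).\]
Both $H$ and $D$ obey the chain rule exactly.

We write $A\lesssim B$ if for every negligible $s$ there is a negligible $a$ with $\Pr[A>B+a]\le2^{-s}$. Thus one inequality for each subset of $[N]$ can be assumed to hold simultaneously. An event is \emph{large} if its probability is at least $2^{-a}$ for a negligible $a$. The following rules come from Markov's inequality and counting.
\begin{enumerate}
\item[(R1)] $D(f|g)\gtrsim0$ and $H(f|g,g')\lesssim H(f|g)$. If $f$ is a balanced function of $f'$, then $D(f|g)\lesssim D(f'|g)$.
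\item[(R2)] Conditioning on a large event changes every $H(f)$ negligibly, in the sense of $\lesssim$, and so preserves all such inequalities. By such conditioning we may \emph{fix} any data of negligible bit length, such as a subset of $[N]$ or the integer part of some $H(f|g)$.
\item[(R3)] If $H(f|g)\lesssim s$ for a number $s$, then on a large event there is an \emph{index} $\beta$ of $\lesssim s$ bits such that $(g,\beta)$ determines $f$. Conditioning on $\beta$ raises any deficiency by $\lesssim s$.
\item[(R4)] Let $D(z_1,\dots,z_N|\gamma)\lesssim s$, and let $E_i$ be a set of density at most $2^{-\mu}$ determined by $(\gamma,z_{<i})$. Then $\mu\cdot|\{i:z_i\in E_i\}|\lesssim s$.
\end{enumerate}
For (R4), note that at most a $2^{N-\mu m}$ fraction of all tuples hit $m$ of the sets.

Whenever a statement holds ``on a large event'', we condition on that event. Each such step fixes some data or discards at most half of the space, so its loss does not depend on errors accumulated earlier. A negligible number of steps therefore still leaves a large event.

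\begin{lemma}\label{lem:online}
Let $V=(V_0,\dots,V_N)$ and $b=(b_1,\dots,b_N)$ be variables, and let $c_i$ determine $(V_{<i},b_{<i})$. Then
\[\sum_{i\ge1}H(b_i|V_{\le i},b_{<i})\lesssim H(b|V)+\sum_{i\ge1}D(V_i|c_i).\]
\end{lemma}
\begin{proof}
Expanding $H(V,b|V_0)$ in two ways gives
\[H(V|V_0)+H(b|V)=\sum_i H(V_i|V_{<i},b_{<i})+\sum_iH(b_i|V_{\le i},b_{<i}).\]
Bound $H(V|V_0)$ by the logarithm of its range, and use $H(V_i|V_{<i},b_{<i})\gtrsim H(V_i|c_i)$.
\end{proof}

In the next two lemmas, $e_i$ is an edge with endpoints $x_i,y_i$ in a biregular bipartite multigraph. The graph is determined by a variable $\gamma$ and has second singular value at most $2^{-\mu}$.

\begin{lemma}\label{lem:spectral}
$\displaystyle\min_{Z\subseteq[N]}\big(2\mu|Z|+D(x_{\bar Z}|x_Z,\gamma)\big)\lesssim D(e|x,\gamma)+D(e|y,\gamma)$.
\end{lemma}
\begin{proof}
Condition on $\gamma$, and let $p(\cdot)$ denote densities relative to the uniform measures. The right side equals $\log\frac{p(e)^2}{p(x)p(y)}$. Let $\mathcal X$ be the set of $x$ at which the left side is at least $m+a$, and put $f=1_{\mathcal X}\sqrt{p(x)}$. The probability that $x\in\mathcal X$ while the right side is at most $m$ is at most
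\[2^{m/2}\,\mathbb E_{\rm unif}\big[f(x)\sqrt{p(y)}\big]\le2^{m/2}\langle f,Wf\rangle^{1/2},\]
where $W$ is the two-step walk on the product graph. Let $E_Z$ be conditional expectation given $x_Z$. Tensoring the spectral bound gives $W\preceq\sum_Z4^{-\mu|Z|}E_Z$. On $\mathcal X$ we have $p(x)/p(x_Z)\ge2^{m+a}4^{-\mu|Z|}$. So $\mathcal X$ has density at most $2^{-m-a}4^{\mu|Z|}$ in every slice with $x_Z$ fixed, and by Cauchy--Schwarz this also bounds $\langle f,E_Zf\rangle$. The probability is therefore at most $2^{(N-a)/2}$. Sum over the $\poly\log n$ relevant integers $m$.
\end{proof}

\begin{lemma}[Lifting]\label{lem:lift}
Suppose that $D(e|\gamma)\lesssim s$, and that each $a_i$ is determined both by $(\gamma,x)$ and by $(\gamma,y,e_{\le i})$. On a large event there are a fixed set $Z$ with $\mu|Z|\lesssim2s$ and an index $\beta$ of $\lesssim4s$ bits such that $(\gamma,\beta,x_Z,x_{\le i})$ determines $a_i$ for every $i$.
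\end{lemma}
\begin{proof}
Start from $\gamma$ and reveal data in steps $i=0,\dots,N$. Let $I_i=\{i\}$ if $i\ge1$ and $x_i$ is still hidden, and $I_i=\emptyset$ otherwise. In step $i$ reveal $x_{I_i}$, then $a_i$ (if $i\ge1$), and call everything known at this point $\gamma_i'$. Then reveal $x_{S_i}$, where $S_i$ is a set of hidden coordinates maximizing $D(x_S|\gamma_i')-\mu|S|$, and call everything known $\gamma_i$. Fix all these sets. By maximality and the chain rule, for every $S$ still hidden after step $i$ and every $Z\subseteq S_i$,
\begin{equation}\label{eq:dense}
D(x_S|\gamma_i)\lesssim\mu|S|,\qquad D(x_{S_i\setminus Z}|x_Z,\gamma_i')\gtrsim\mu|S_i\setminus Z|.
\end{equation}

The pieces $S_0,I_1,S_1,\dots$ partition $[N]$. For a piece $B$, let $\gamma_B$ be what is known just before it, and put $\cost(B)=D(e_B|x_B,\gamma_B)+D(e_B|y_B,\gamma_B)$. Now $\gamma_B$ is determined by $(\gamma,x)$, and also by $\gamma$, $y$ and the edges of earlier pieces. So by the chain rule the total cost is $\lesssim2s$.

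Lemma~\ref{lem:spectral} and \eqref{eq:dense} give $\mu|S_i|\lesssim\cost(S_i)$ and $D(x_{I_i}|\gamma_{i-1})\lesssim\cost(I_i)$. Hence
\[D(x_{I_i\cup S_i}|\gamma_{i-1})\lesssim\cost(I_i)+2\cost(S_i),\]
by the second of these bounds if $S_i$ is empty and by \eqref{eq:dense} otherwise. Lemma~\ref{lem:online}, with $V_0=\gamma_0$ and $V_i=x_{I_i\cup S_i}$, now gives $\sum_iH(a_i|\gamma_{i-1},V_i)\lesssim4s$. Let $Z=\bigcup_iS_i$, and let $\beta$ consist of the indices of the $a_i$.
\end{proof}

\section{Games and the Flag Test}\label{sec:test}

\subsection{Games}

\begin{definition}[Game]
In a $t$-prover game for a language, the verifier picks a uniform element $r$ of a set of size $\poly(n)$. Each prover receives a \emph{view}, which is a function of $r$, and answers with a bit string of fixed length. The verifier applies a Boolean circuit $\varphi_r$ to the answers. Views and circuits are computable in polynomial time. The \emph{decision size} $S$ bounds the number of wires of $\varphi_r$, including its inputs. We require perfect completeness, and define the soundness error as for PCPs.
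\end{definition}

\subsection{Trees of Windows}

Let $h$ be a large integer with $h\le(\log\log n)^{0.9}$, and let $M=2^{h-1}$. Take fields $\F=\F_1=\F_2\subset\F_3\subset\dots\subset\F_h$, each proper extension being quadratic. A \emph{$j$-window} is an $\F_j$-affine space of dimension $4j$, and a $0$-window is a point. A \emph{sub-window} of a $j$-window $y$ is a $(j-1)$-window in $y$ whose $\F_j$-affine span has dimension $4(j-1)$. At least half of the $(j-1)$-windows in $y$ are sub-windows. By Fact~\ref{fact:vanish},
\begin{equation}\label{eq:finger}
\text{a nonzero polynomial map on $y$ vanishes on a random sub-window w.p. at most }|\F_j|^{-j/2}.
\end{equation}
Every window gets a canonical affine parametrization by $\F_j^{4j}$.

Consider the complete binary tree whose root has height $h$ and whose $M$ leaves have height $1$. The two children of a node have \emph{types} $0$ and $1$. Give each leaf one extra child of height $0$, called its \emph{point}. The root gets the window $\F_h^{4h}\cong\F^{h2^h}$, and every other node $v$ gets a sub-window $y_v$ of its parent's window. The \emph{label} of $v$ is $y_v$ written in its parent's coordinates. The tuple $\pi$ of all labels is uniformly random. There are $2^{h-j}$ nodes of height $j\ge1$, and
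\begin{equation}\label{eq:cap}
M\lambda/2\le2^{h-j}\log|\F_j|\le M\lambda.
\end{equation}
Hence $\pi$ takes $O(h^3M\lambda)$ bits.

\begin{definition}[Flag views]
For $2\le j<h$ and $b\in\{0,1\}$, the view $V_p(\pi)$ of the \emph{flag prover} $p=(j,b)$ consists of the labels at heights above $j$ and the windows in all subtrees rooted at type-$b$ nodes of height $j-1$. He \emph{sees} the leaves of these subtrees.
\end{definition}
By symmetry, $V_p$ is a balanced function of $\pi$.

We generate the two lowest levels in a special way. Fix a \emph{budget} $\Delta$ with $\lambda\le\Delta\le M\lambda$, let $E=\lceil10\Delta/\lambda\rceil$, and fix distinct $\theta_1,\dots,\theta_M\in\F$.

\begin{definition}[Round]
A \emph{round} is a uniformly random tuple $x=(u,\xi,\Lambda,\eta)$. Here $u$ consists of the labels at heights $2$ and above, and an affine bijection $g_i$ of $\F^8$ for each leaf $i$. The \emph{noise} $\xi,\Lambda,\eta$ consists of univariate polynomials with coefficients in $\F^4$, $\F^{4\times4}$, $\F^4$, of degrees less than $E$, $E$, $2E$ respectively. The labels of leaf $i$ and of its point are obtained by applying $g_i$ to
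\[\big\{(z,\ \Lambda(\theta_i)(z-\xi(\theta_i))+\eta(\theta_i)):z\in\F^4\big\}\qquad\text{and}\qquad(\xi(\theta_i),\eta(\theta_i)).\]
The \emph{point view} is $x^\pt=(u,\xi,\eta)$ and the \emph{window view} is $x^\win=(u,\Lambda,\eta-\Lambda\xi)$.
\end{definition}
The resulting $\pi$ is uniform, and the noise takes $O(\Delta)$ bits. The point view determines all points and hides $\Lambda$. The window view determines all leaf windows and hides $\xi$.

\subsection{Soundness of the Test}

In the next theorem $x$ is a variable whose values are rounds. It need not be uniform. The variable $c$ should be thought of as the context in which the round is played.

\begin{theorem}[Flag test]\label{thm:flag}
There is a constant $C_1$ for which the following holds. Let $D(x|c)\lesssim\Delta$, and let $\cS$ be a fixed set of at least $C_1h^2(\log h)\Delta/\lambda$ leaves. For $i\in\cS$, let $w_i$ be a polynomial map of degree at most $d_i$ on the window of $i$, and let $a_i$ be its value at the point $z_i$ of $i$. Let $\Phi_i$ be a system of equations, determined by $c$, with $\Phi_i(z_i,a_i)=0$, such that $\Phi_i(z,f(z))$ is a polynomial map of $z$ whenever $\deg f\le d_i$. Assume:
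\begin{enumerate}
\item[(a)] $(c,x^\win)$ determines $w$, $(c,x^\pt)$ determines $a$, and $H(w|c,\pi)\lesssim\Delta$.
\item[(b)] $\sum_pH(a_p|c,V_p)\lesssim h\Delta$, where $p$ ranges over the flag provers and $a_p$ lists the $a_i$ of the leaves that $p$ sees.
\item[(c)] We are given at most two \emph{observers}. An observer is a variable $O=(v,V,b)$ that determines the first component of every $a_i$, where $c$ determines $v$, $V$ is $x$ or $\pi$, and $H(b|v,V)\lesssim\Delta$.
\end{enumerate}
Then on a large event there are a fixed $i\in\cS$ and a polynomial map $f$ of degree at most $d_i$ on the root window such that $\Phi_i(z,f(z))\equiv0$ and each observer determines the first component of $f$.
\end{theorem}
The proof is in Section~\ref{sec:analysis}.

\section{Composition}\label{sec:comp}

\begin{theorem}[Composition Theorem]\label{thm:comp}
There are constants $h_0$ and $0<c_*\le1/2$ for which the following holds. Let $L\ge2$ and $h\ge h_0+\log L$ be at most $(\log\log n)^{0.9}$. Put $M=2^{h-1}$ and $\rho=\lceil h^5\log h\log(4L)\rceil$, and let $1\le k\le\rho$ and $\sqrt{\log n}\le R=O(\log n)$. Suppose a language has a $t$-prover game with soundness error $2^{-R}$ and decision size $S$, where $\log S\le R/8^h$. Then it has a game with
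\begin{itemize}
\item $t+O(L+kh)$ provers and $O(R)$ additional random bits,
\item soundness error $2^{-c_*Rk/\rho}$,
\item total answer length $O(tR)+2^{O(L+h)}S^{4/M^{L-1}}R$, and decision size polynomial in this.
\end{itemize}
\end{theorem}

The rest of this section is the proof. With $C_2$ a large constant, set
\[T=4L,\qquad\lambda=\Big\lfloor\frac R{Th^3M}\Big\rfloor,\qquad\Delta=\Big\lfloor\frac{M\lambda}{C_2h^2\log h\log T}\Big\rfloor.\]
If $h_0$ is large, then $\lambda\le\Delta$ and $\lambda/\log S$ exceeds any constant we need. Also $k\Delta T=\Theta(Rk/\rho)$ and $k\Delta T\le R$.

A \emph{claim} about a polynomial map $w:\F^4\to\F^\kappa$ is a list of assertions $w(z)=a$. We first reduce the given game to a claim, and then reduce claims to smaller claims.

\subsection{The Outer Claim}

Assume that $\varphi_r$ consists of NAND gates. Identify its wires with a set $\Omega\subset\F$, in such a way that the set $\Omega_p$ of wires carrying prover $p$'s answer does not depend on $r$. Let $\Gamma\subset\Omega$ be the set of gates, and let the polynomials $\mathrm{in}_1,\mathrm{in}_2$, of degree less than $S$, map each gate to its inputs. Let $\van_A$ be the vanishing polynomial of $A$, and let $\bar a_p$ interpolate $p$'s answer on $\Omega_p$.

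An accepting computation gives a polynomial $\alpha$ that interpolates the wire values, equals $1$ at the output wire, and satisfies
\begin{equation}\label{eq:outer}
\alpha^2-\alpha=\van_\Omega\,\alpha',\qquad
\alpha-1+(\alpha\circ\mathrm{in}_1)(\alpha\circ\mathrm{in}_2)=\van_\Gamma\,\alpha'',\qquad
\alpha-\van_{\Omega_p}\alpha_p=\bar a_p
\end{equation}
for suitable quotients. Regard $w_\emptyset=(\alpha,\alpha',\alpha'',\alpha_1,\dots,\alpha_t)$ as a map on $\F^4$, identifying $\F$ with the first axis. It has $\kappa_0=t+3$ components and degree at most $d_0=2S^2$.

The verifier picks $\zeta\in\F^\nu$, where $\nu=\lceil12R/\lambda\rceil$. Write $\omega=(r,\zeta)$. Each old prover now also sees $\zeta$, and answers only with the values $\bar a_p(\zeta_j)$. A new prover sees $\omega$ and states the values of $w_\emptyset$ at the output wire and at all $\zeta_j$, $\mathrm{in}_1(\zeta_j)$, $\mathrm{in}_2(\zeta_j)$. This is the \emph{outer claim}. The \emph{outer checks} are the output condition and \eqref{eq:outer} at each $\zeta_j$.

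\begin{claim}\label{cl:outer}
On a no-instance, let $w_\emptyset$ be any map of degree at most $|\F|^{1/3}$ that depends only on $r$. The probability that the outer checks pass and $w_\emptyset$ satisfies the outer claim is at most $2^{1-R}$.
\end{claim}
\begin{proof}
Distinct polynomials of degree at most $|\F|^{1/2}$ agree on $\zeta$ with probability at most $2^{-6R}$. So we may assume that the first two identities in \eqref{eq:outer} hold. For each old view of $p$, list the polynomials of degree at most $|\F|^{1/2}$ that match his answer with probability at least $2^{-2R}$ over $\zeta$. There are at most $2^{2R+1}$ of them. Except with probability $3\cdot2^{-2R}$, if $\alpha-\van_{\Omega_p}\alpha_p$ matches his answer then it is the unique member of the list that does. Let $p$ answer the old game with the restriction of that member to $\Omega_p$. For each fixed $\zeta$ this is a strategy, and it wins in all remaining cases. The total is at most $2^{-R}+2^{1-6R}+3t2^{-2R}\le2^{1-R}$, as $t\le S$.
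\end{proof}

\subsection{Reducing a Claim}\label{sec:reduce}

Let $w:\F^4\to\F^\kappa$ have degree at most $d$, and let $B=\lceil(d+1)^{1/M}\rceil$. Let $\iota(z)\in\F^{4M}$ list the powers $z_s^{B^e}$ for $s\le4$ and $0\le e<M$. Writing exponents in base $B$ gives a polynomial $\hat w(X,Y)$, of degree at most $4M(B-1)+\kappa$, with $\hat w(\iota(z),Y)=\sum_sw_s(z)Y^s$. For each true assertion $w(z)=a$, division gives polynomials $g_{z,e}$ of no larger degree with
\begin{equation}\label{eq:quot}
\hat w(X,Y)-\sum_sa_sY^s=\sum_{e=1}^{4M}(X_e-\iota(z)_e)\,g_{z,e}(X,Y).
\end{equation}
The \emph{extension} of $w$ for a claim is $f=(\hat w,(g_{z,e}))$. As $4M+1\le h2^h$, it is a map on the root window. Its first component depends only on $w$. The \emph{equations} of the claim are \eqref{eq:quot}.

Conversely, suppose that some $f$ of degree $d'$ satisfies the equations identically. Set unused variables to zero, and define $w_s(z)$ as the coefficient of $Y^s$ in $f_1(\iota(z),Y)$. This \emph{decoded} map satisfies the claim, has degree at most $d'B^M$, and depends only on $f_1$.

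We apply the reduction $L$ times. The numbers of components are $\kappa_1=1+4M(3\nu+1)$ and $\kappa_m=1+4M$ for $m\ge2$, all of which are $2^{O(h)}$. The honest degrees are given by $B_m=\lceil(d_m+1)^{1/M}\rceil$ and $d_{m+1}=4M(B_m-1)+\kappa_m$. Then $d_1=O(MS)$, and $d_{m+1}+1\le2^{O(h)}(d_m+1)^{1/M}$ for $m\ge1$. Hence
\[d_L+1\le2^{O(h)}S^{1/M^{L-1}}.\]
The decoded degrees are $d_L'=d_L$ and $d_m'=d_{m+1}'B_m^M$. Since $\log B_m^M\le M+\log(d_m+1)$, each $\log d_m'$ is $O(\log S)$ plus a negligible term. So $d_m'\le|\F|^{1/3}$.

\subsection{The Composed Game}

\paragraph{One group.}
Take rounds $x_1,\dots,x_T$, with label tuples $\pi_1,\dots,\pi_T$. A \emph{path} is an increasing sequence of at most $L$ round numbers of alternating parity. We write $J\sigma$ for the path $J$ followed by $\sigma$.

For every path $J$ and leaf $i$ we define an honest map $w_{J,i}$ and a claim about it. For the empty path these are $w_\emptyset$ and the outer claim. Given those of $(J,i)$, let $w_{J\sigma,i}$ be the extension of $w_{J,i}$, restricted to the window of leaf $i$ in round $\sigma$. This window is parametrized by $\F^4$. Let $a_{J\sigma,i}$ be the value at the point of the leaf. The claim of $(J\sigma,i)$ asserts this one value. We say that $a_{J\sigma,i}$ and $w_{J\sigma,i}$ \emph{belong to} round $\sigma$.

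The provers are as follows.
\begin{itemize}
\item $A_\tau$, for $\tau\in[T]$, sees $\omega$, $x_{<\tau}$ and $x_\tau^\pt$. He gives all $a_{J,i}$ belonging to round $\tau$.
\item $P_\tau$, for $\tau\in[T]$, sees $\omega$, $x_{<\tau}$, $x_\tau^\win$ and all rounds of the other parity. For each $J$ ending in $\tau$ he gives the first components of all $a_{J\sigma,i}$ or, if $|J|=L$, all $w_{J,i}$.
\item $P_0$ sees $r$ and all rounds, but not $\zeta$. He gives the first components of all $a_{(\sigma),i}$.
\item $Q$ sees $\omega$ and $\pi_1,\dots,\pi_T$. He gives all $a_{J,i}$, and all $w_{J,i}$ with $|J|=L$.
\item Each flag prover $p$ sees $\omega$ and $V_p(\pi_1),\dots,V_p(\pi_T)$. He gives all $a_{J,i}$ for the leaves he sees.
\end{itemize}
The verifier checks that all answers for the same quantity agree. It checks that each $a_{J\sigma,i}$ satisfies the equations of the claim of $(J,i)$ at the point of leaf $i$ in round $\sigma$. For $|J|=L$ it checks that $w_{J,i}$, given by its coefficients of degree at most $d_L$, satisfies its claim.

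\paragraph{All groups.}
The verifier makes the outer checks and runs $k$ groups with the same $\omega$. Let $\mathcal U$ be the range of the component $u$ of a round. Choose \emph{seeds} $y^1,\dots,y^k\in\mathcal U^T$ by a random walk on an expander with singular value $2^{-\Delta T}$. For each group $g$ and round $\tau$, follow a random edge out of $y^g_\tau$, in an expander on $\mathcal U$ with singular value $2^{-\Delta}$, to obtain $u^g_\tau$. Choose all the noise independently.

Each group has \emph{private} copies of $P_0$, $Q$ and the flag provers, with the views above. The provers $A_\tau$ and $P_\tau$ are \emph{shared} and answer for all groups. They see the whole walk and their views in all groups, and with each $u^g_\tau$ they see the edge that led to it.

\paragraph{Completeness and parameters.}
The map $w_{J,i}$ depends only on $\omega$, the windows of leaf $i$ in the rounds of $J$, and its points in all but the last of these rounds. So every honest prover can compute his answers, and all checks pass. The new randomness is $O(\nu\lambda+Th^3M\lambda+k\Delta T)=O(R)$. The outer answers take $O(tR)$ bits, and each other prover gives at most $2^{O(L+h)}(d_L+1)^4$ field elements. All checks are field arithmetic with constants computed from the randomness.

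\subsection{Soundness}

Let $\eps$ be a small constant. Suppose that on a no-instance some strategy is accepted with probability at least $2^{-\eps k\Delta T}$. Our probability space is the verifier's randomness conditioned on acceptance. The randomness of the groups has deficiency $\lesssim\eps k\Delta T$ given $\omega$.

\paragraph{Step 1: isolating a group.}
\begin{claim}\label{cl:group}
On a large event there are a fixed group, a fixed set $Z$ of $O(\eps T)$ of its rounds, and a variable $c_0$ that includes $\omega$ and $x_Z$, with the following properties. First, $D(x_{\bar Z}|c_0)\lesssim O(\eps\Delta T)$. Second, the answers of each $A_\tau$ and $P_\tau$ for this group are determined by $c_0$ and his one-group view.
\end{claim}
\begin{proof}
We order the randomness of a group into $2T$ blocks in three ways. The first takes the rounds in increasing order and splits each as $(x^\pt,\Lambda)$. The other two take all rounds of one parity, then the rest in increasing order, and split each as $(x^\win,\xi)$. The one-group view of each shared prover is $\omega$ and a prefix of one of these orders.

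Regard each block as an edge $e_i^g$ of a bipartite graph. If the block contains $u_\tau^g$, the edge consists of the expander edge and the noise in the block, and joins the block to the seed $y_\tau^g$. Otherwise it joins the block to a single dummy vertex. All singular values after the first are at most $2^{-\Delta}$.

For each order let $c_i^*$ consist of $\omega$, the walk, and the edges $e_{<i}$ of all groups. By the chain rule, $\sum_g\sum_iD(e_i^g|c_i^*)\lesssim\eps k\Delta T$. Next, given $\omega$, the values of $y^g$ with $D(y^g|\omega)\ge20\eps\Delta T$ have density at most $2^{-20\eps\Delta T}$. By the bound for expander walks, the number $m$ of groups with such a seed satisfies $m(20\eps\Delta T-1)\lesssim\eps k\Delta T$. So we can fix a group $g$ for which $D(y^g|\omega)$ and all three sums $\sum_iD(e_i^g|c_i^*)$ are $\lesssim20\eps\Delta T$. In particular $D(e^g|\omega)\lesssim O(\eps\Delta T)$.

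For each order, let $b_i$ be the group-$g$ answer of the shared prover whose prefix ends at block $i$, if there is one. All $b_i$ are determined by the answer of $Q$, hence by $\omega$ and the rounds of the group. Apply Lemma~\ref{lem:online} with $V_0=(\omega,y^g)$ and $V_i=e_i^g$. By (R3) we get an index $\beta'$ of $O(\eps\Delta T)$ bits such that $(\omega,\beta',y^g,e^g_{\le i})$ determines $b_i$. Now apply Lemma~\ref{lem:lift} with $\gamma=(\omega,\beta')$ and $\mu=\Delta$. Let $Z$ consist of all rounds that meet the three resulting sets of blocks. Let $c_0$ consist of $\omega$, $x_Z$ and all the indices.
\end{proof}

From now on we consider only this group. Let $c_\tau$ consist of $c_0$, $x_{<\tau}$ and all rounds of parity opposite to $\tau$. Then $(c_\tau,x_\tau^\pt)$ determines the answer of $A_\tau$, and $(c_\tau,x_\tau^\win)$ determines that of $P_\tau$.

For a nonempty path $J$ ending in $\tau$, call $(J,i)$ \emph{open} if there is a variable $w_{J,i}$ such that
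\begin{itemize}
\item it is a map of degree at most $d'_{|J|}$ that satisfies the claim of $(J,i)$, and
\item it is determined by $(c_\tau,x_\tau^\win)$, and also by the view of $Q$.
\end{itemize}
Pairs with $|J|=L$ are open, and conditioning keeps open pairs open. The next three steps either open a new pair on a large event or reach a contradiction. There are at most $2^TM$ pairs, a negligible number, so repeating these steps completes the proof.

\paragraph{Step 2: good rounds.}
For $\tau\notin Z$ put $D_\tau=D(x_\tau|c_\tau)$. The chain rule, applied to each parity, gives $\sum_\tau D_\tau\lesssim O(\eps\Delta T)$.

Fix a private prover $p$ and a parity, and let $\tau$ range over the rounds of that parity outside $Z$. Let $V_\tau$ be $p$'s view of round $\tau$, and let $V_0$ be the rest of his view. Let $b_\tau$ list his answers that belong to round $\tau$. For $p=Q$, include in $b_\tau$ the maps $w_{J,i}$ of all open pairs that belong to round $\tau$. Then $V$ determines $b$, and $c_\tau$ determines $(V_{<\tau},b_{<\tau})$. By Lemma~\ref{lem:online}, the quantities $\ell_{p,\tau}=H(b_\tau|V_{\le\tau},b_{<\tau})$ satisfy
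\begin{equation}\label{eq:private}
\sum_\tau\ell_{p,\tau}\lesssim O(\eps\Delta T).
\end{equation}

We need a local version of this for $P_\tau$, where $\tau\notin Z$. Let $\sigma$ range over the later rounds of opposite parity outside $Z$. Put $V_0=(c_0,x_{<\tau},x_\tau^\win)$ and $V_\sigma=x_\sigma$, and let $b_\sigma$ list the answers of $P_\tau$ that belong to round $\sigma$. Put $\ell_{\tau,\sigma}=H(b_\sigma|V_{\le\sigma},b_{<\sigma})$. Then for every $s$,
\begin{equation}\label{eq:local}
\sum_{\sigma\le\tau+s}\ell_{\tau,\sigma}\lesssim\sum_{\tau\le\tau'\le\tau+s,\ \tau'\notin Z}D_{\tau'}.
\end{equation}
To see this, truncate $V$ and $b$ at $\tau+s$. Let $z$ consist of the noise $\xi$ of round $\tau$ and the rounds in $(\tau,\tau+s]\setminus Z$ with the parity of $\tau$. Since the $A$ provers also give $b$, it is determined by $(V,z)$. Both $V$ and $b$ are determined by $(c_\tau,x_\tau^\win)$. Therefore
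\[H(b|V)=H(z|V)-H(z|V,b)\lesssim D(z|c_\tau,x_\tau^\win).\]
This is $\lesssim$ the sum of the terms on the right of \eqref{eq:local} that have the parity of $\tau$. Lemma~\ref{lem:online} contributes the other terms.

Fix the integer parts of all these quantities, and replace any negative one by zero. Give each round in $Z$ weight $\Delta$, and give each other round the weight
\[D_\tau+\ell_{Q,\tau}+\ell_{P_0,\tau}+\frac1h\sum_{p\text{ flag}}\ell_{p,\tau}.\]
The total weight is $O(\eps\Delta T)$. Call $\tau$ \emph{good} if every interval starting at $\tau$ has average weight at most $\Delta/100$. The other rounds can be covered greedily by disjoint intervals of larger average weight. So for small $\eps$ there are at most $T/1000$ of them.

Call $(\tau,\sigma)$ a \emph{good pair} if $\tau<\sigma$ are good rounds of opposite parity and $\ell_{\tau,\sigma}\le\Delta$. By \eqref{eq:local}, if $\tau$ is good then at most $s/25$ rounds $\sigma\in(\tau,\tau+s]$ have $\ell_{\tau,\sigma}>\Delta$.

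\paragraph{Step 3: opening a pair.}
Say that leaf $i$ is \emph{stuck} at a good pair $(\tau,\sigma)$ if, for some path $J$ ending in $\tau$, the pair $(J\sigma,i)$ is open and $(J,i)$ is not. Suppose at least $M/(10^6\log T)$ leaves are stuck at $(\tau,\sigma)$. For large $C_2$ this is enough for Theorem~\ref{thm:flag}.

Apply that theorem to round $\sigma$, with $c=c_\sigma$, $w_i=w_{J\sigma,i}$, and $\Phi_i$ the equations of the claim of $(J,i)$. Here $J$ may depend on $i$. Hypotheses (a) and (b) hold because these pairs are open and $\sigma$ is good. The two observers are the variables $((V_{<\sigma},b_{<\sigma}),V_\sigma,b_\sigma)$ defined in Step 2 for $Q$ and for $P_\tau$. The first is determined by the view of $Q$, and the second by $(c_\tau,x_\tau^\win)$. Decoding the resulting map $f$ as in Section~\ref{sec:reduce} opens $(J,i)$.

\paragraph{Step 4: the contradiction.}
Suppose instead that fewer than $M/(10^6\log T)$ leaves are stuck at each good pair. Call $\tau$ \emph{heavy} for $i$ if, for some $s$, leaf $i$ is stuck at more than $s/25$ pairs $(\tau,\sigma)$ with $\sigma\le\tau+s$. Round $s$ up to a power of two and use Markov's inequality. This shows that each $\tau$ is heavy for at most a $10^{-4}$ fraction of the leaves. So at least half of the leaves have at most $T/1000$ heavy rounds.

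Fix such a leaf $i$, and call a round \emph{usable} if it is good and not heavy. From a usable $\tau$, move to the first usable $\sigma$ such that $(\tau,\sigma)$ is a good pair at which $i$ is not stuck. Suppose this skips $s$ rounds, or that $s$ rounds remain and there is no such $\sigma$. At least $s/2$ of these rounds have the right parity. At most $2s/25$ are excluded because $\ell_{\tau,\sigma}>\Delta$ or $i$ is stuck. So at least $s/3$ are unusable. Hence at most $3T/500$ rounds are skipped in all, and every usable $\sigma\le T/2$ starts a path of length $L$. That path is open for $i$, and by backward induction so is $((\sigma),i)$.

By averaging, some good $\sigma$ has $((\sigma),i)$ open for at least $M/4$ leaves. Apply Theorem~\ref{thm:flag} to round $\sigma$, with the observer defined by $P_0$, and decode. We obtain a map $w_\emptyset$ of degree at most $d_0'$ that satisfies the outer claim and is determined by $r$ and the rounds. This happens on an event whose unconditional probability is at least $2^{-\eps k\Delta T}$ divided by two to a negligible power, which exceeds $2^{1-R}$. The outer provers do not see the randomness of the groups, so fixing it contradicts Claim~\ref{cl:outer}. This proves Theorem~\ref{thm:comp}. \qed

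\section{Proof of Main Theorem}\label{sec:main}

We apply Theorem~\ref{thm:comp} in three stages. Start with the game in which one prover sends an NP witness. It has error $0$ and $S=\poly(n)$. Put $R=C\log n$, with $C$ so large that $\psi=R/\log S$ exceeds a large constant. After each application we replace $R$ by $c_*Rk/\rho$. These values decrease geometrically, so the total randomness is $O(\log n)$. Let $L^*=\lceil\sqrt{\log\log n}\rceil$.

\medskip\noindent{\sf Stage I.}
Apply the theorem repeatedly with $L=\min(L^*,\lfloor\psi^{1/4}\rfloor)$, $h=h_0+\lceil\log L\rceil$ and $k=\rho$. Then $8^h\le\psi$, as required. Each application adds $O(L)$ provers and gives decision size $(\log n)^{O(1)}S^{O(1/M^{L-1})}$. So it raises $\psi$ to at least $\min(2^L\psi,\sqrt{\log n})$.

Stop when $\psi\ge8^{L^*}$. This takes $O(\log^*n)$ applications. The values of $L$ at least double until they reach $L^*$, and at most three applications use $L^*$. We now have $O(L^*)$ provers and $R=\log n/2^{O(\log^*n)}$.

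\medskip\noindent{\sf Stage II.}
Apply the theorem once, with $L=\lceil2(\log\log n)/h\rceil+1$ and one of the following choices.
\begin{enumerate}
\item[(i)] $h=\lceil(\log\log n)^{1/7}\rceil$ and $k=\rho$. This gives $t=(\log\log n)^{6/7+o(1)}$ provers and $R=\log n/2^{O(\log^*n)}$.
\item[(ii)] $h=L^*$ and $k=1$. This gives $t=O(\sqrt{\log\log n})$ provers and $R=\log n/(\log\log n)^{5/2+o(1)}$.
\end{enumerate}
In both cases $M^{L-1}\ge\log n$, so the decision size becomes $\poly\log n$.

\medskip\noindent{\sf Stage III.}
Choose any $R'$ with $\sqrt{\log n}\le R'\le R$. Apply the theorem with $R'$, $L=h=\lceil\sqrt{\log\log\log n}\rceil+2$ and $k=\rho$. Now $S^{4/M^{L-1}}=O(1)$ and $2^{O(L+h)}=(\log\log n)^{o(1)}$. The result has $O(t)$ provers, total answer length $O(tR')$ and error $2^{-c_*R'}$.

\medskip
Write down the provers' answer tables as a proof, cutting the answers into symbols of $\lfloor R'/a\rfloor$ bits for a parameter $a\ge1$. The verifier makes $O(at)$ queries. Sampling its randomness with fair coins costs a factor of $2$ in the error.

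Choice (ii), with $a=1$ and $R'=\lceil(\log(1/\delta)+1)/c_*\rceil$, proves Theorem~\ref{thm:sqrt}.

For Main Theorem~\ref{thm:main}, use choice (i) with $R'=\min(R,\log n)$. Repeat the verifier $O(\log n/R')=2^{O(\log^*n)}$ times along a walk on an expander with singular value $2^{-R'}$. This uses $O(\log n)$ coins and brings the error to $1/n$. The number of queries is $a(\log\log n)^{6/7+o(1)}$, and the alphabet has size at most $n^{1/a}$. Take $a=1$ or $a=(\log\log n)^{1/100}$. \qed

\section{Analysis of the Flag Test}\label{sec:analysis}

We prove Theorem~\ref{thm:flag} by gluing polynomial maps from the leaves up to the root. The difficulty is that there are $h$ levels, so the information bounds must not grow by a constant factor at each level. Lemma~\ref{lem:glue} makes the growth additive.

\subsection{One Window}

Let $\K=\F_j$, and let $U$ be a $\K$-affine space of dimension at least $4j+4$. Let $y$ be a random $j$-window in $U$ and $y'$ a random sub-window of $y$. The inclusion graph of the pairs $(y,y')$ factors through the $\K$-span of $y'$. So its second singular value is at most $|\K|^{-1/3}$, by Fact~\ref{fact:incl}. A \emph{table} is a partial assignment of polynomial maps to windows. The maps have a fixed number $\kappa$ of components and a fixed degree bound.

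\begin{lemma}\label{lem:one}
Let $\eps=|\K|^{-1/100}$. For every table $\mathsf B$ on sub-windows there is a list of at most $|\K|^{1/8}$ polynomial maps on $U$ with the following property. If no entry of a table $\mathsf A$ is a restriction of a member of the list, then $\Pr[\mathsf A(y)|_{y'}=\mathsf B(y')]<\eps$.
\end{lemma}
\begin{proof}
List the maps that agree with $\mathsf B$ on at least an $\eps^4$ fraction of the $y'$. Fact~\ref{fact:vanish} and the Johnson bound give the size. Suppose $\mathsf A$ is accepted with probability at least $\eps$.

\emph{A map for each $y'$.}
Let $\mathcal Y(y')$ be the set of windows accepted with $y'$, and let $p(y')$ be its density among the windows containing $y'$. Pick a point $z$ outside the span of $y'$, and independent windows $y_1,y_2$ containing $y'$ and $z$. Let $\eta(y')$ be the probability that both lie in $\mathcal Y(y')$ and $\mathsf A(y_1)(z)\ne\mathsf A(y_2)(z)$. In that event the two entries agree on $y'$ but differ on the span $w$ of $y'$ and $z$. Given $(w,y_1,y_2)$, the distribution of $y'$ is invariant under the affine group of $w$. So $\mathbb E\,\eta(y')\le|\K|^{-1/2}$ by Fact~\ref{fact:vanish}.

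Call $y'$ \emph{good} if $p(y')\ge\eps/4$ and $\eta(y')\le|\K|^{-1/4}$. Fix a good $y'$, and let $g(z)$ be the most common value of $\mathsf A(y)(z)$ over the $y\in\mathcal Y(y')$ that contain $z$. For nonnegative numbers $p_a$ with sum $p$ we have $(p-\max_ap_a)^2\le p^2-\sum_ap_a^2$. Hence, for random $y\in\mathcal Y(y')$ and $z\in y$,
\[\Pr[\mathsf A(y)(z)\ne g(z)]\le|\K|^{-4}+\sqrt{\eta(y')}/p(y')\le|\K|^{-1/10}.\]

Apply Fact~\ref{fact:incl} to the subspaces containing the span of $y'$, in dimensions two and four above it. It shows that two random points of a random $y\in\mathcal Y(y')$ are $|\K|^{-1/10}$-close to a uniform pair in $U$. Using the $\F$-line through these points, we see that each component of $g$ satisfies Theorem~\ref{thm:FS} with error $O(|\K|^{-1/10})$. So $g$ is $O(\kappa|\K|^{-1/10})$-close to a polynomial map $G(y')$. For at least half of the $y\in\mathcal Y(y')$, the maps $G(y')$ and $\mathsf A(y)$ agree on most of $y$, hence on all of $y$. Call these pairs $(y,y')$ \emph{explained}. They have probability at least $\eps/4$.

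\emph{A common map.}
Pick $y$ and a sub-window $y_0'$. Pick independent subspaces $w_1,w_2$ of codimension two in $y$ containing $y_0'$, and a random sub-window $y_s'$ of $y$ inside each $w_s$. Given $y$, the step from $y_0'$ to $y_s'$ is a positive semidefinite walk. By convexity, all three sub-windows are explained with $y$ with probability at least $(\eps/4)^3$.

Given $(w_s,y_0',y_s')$, the window $y$ is uniform among those containing $w_s$. By Fact~\ref{fact:vanish}(3), the maps $G(y_0')$ and $G(y_s')$ are distinct but agree on $y$ with probability $O(1/|\K|)$. Moreover, given $y$, the pair $(w_1,w_2)$ is $O(1/|\K|)$-close to independent. Indeed, both distributions are invariant and put all but $O(1/|\K|)$ of their mass on the single orbit of pairs meeting in codimension four.

So two independent sub-windows of a random $y$ are good and have the same $G$ with probability at least $\eps^3/100$. Let $m_G$ be the density of the good $y'$ with $G(y')=G$. By the spectral bound, $\sum_G(m_G^2+|\K|^{-2/3}m_G)\ge\eps^3/100$. Hence some $m_G\ge\eps^4$. This $G$ is in the list and restricts to an entry of $\mathsf A$, a contradiction.
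\end{proof}

\subsection{Many Windows}

\begin{lemma}[Unique decoding]\label{lem:unique}
For $i\in[N]$, let $z_i$ range over a family of subsets of a space $U_i$, such that every nonzero polynomial map vanishes on at most a $2^{-\mu}$ fraction of the family. Let $v$ determine the $U_i$, and let each of $c$ and $O$ determine $v$. Let $G_i$ be a polynomial map on $U_i$ that lies in a list of size $2^{\mu/4}$ determined by $(c,z_{<i})$. Suppose that $O$ determines every $z_i$ and $G_i|_{z_i}$, and that for some $s\ge\lambda$,
\[D(z|c)\lesssim s,\qquad H(O|v)-H(O|c)\lesssim s.\]
Then on a large event $O$ determines $G_i$ for all $i$ outside a fixed set of size $O(s/\mu)$.
\end{lemma}
\begin{proof}
Take a second outcome, conditionally independent of the first given $O$, and mark its variables with a tilde. Then
\[D(z|c,\tilde c)-D(z|c)=H(\tilde c|c)-H(\tilde c|c,z)\lesssim H(\tilde c|v)-H(\tilde c|O)=H(O|v)-H(O|\tilde c)\lesssim s.\]
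If $G_i\ne\tilde G_i$, then $z_i$ is a set on which two distinct members of the two lists agree. These sets have density at most $2^{-\mu/2}$ and are determined by $(c,\tilde c,z_{<i})$. By (R4), with high probability there are $O(s/\mu)$ such $i$. For each value of $O$ choose the best second outcome, and then fix the set of disagreements.
\end{proof}

\begin{lemma}[Gluing]\label{lem:glue}
For $i\in[N]$, let $(y_i,y_i')$ be a $j$-window and a sub-window in a space $U_i$ as in Lemma~\ref{lem:one}, with $U_i$ determined by $\gamma$. Let $F_i$ be a polynomial map on $y_i$, and let $\phi_i=F_i|_{y_i'}$. Suppose
\[D(y,y'|\gamma)\lesssim\Delta,\qquad H(F|\gamma,y)\lesssim s,\qquad H(\phi|\gamma,y')\lesssim\ell,\]
and put $X=s+\ell+\Delta$. On a large event there is a fixed set $I$, missing $O(X/\log|\K|)$ indices, such that each $F_i$ with $i\in I$ extends to a map $G_i$ on $U_i$ with the same degree bound, and
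\[H(G_I|\gamma,y'_{\bar I})\lesssim s+2\ell+2\Delta.\]
\end{lemma}
\begin{proof}
\emph{Existence.}
Add the indices of $F$ and $\phi$ to $\gamma$, obtaining $\gamma_1$. Apply Lemma~\ref{lem:lift} to the edges $(y_i',y_i)$, with $y'$ in the role of $x$ and $a_i=\phi_i$. We get a set $Z$ of size $O(X/\log|\K|)$ and an index $\beta$ of $O(X)$ bits such that $(\gamma_1,\beta,y_Z',y'_{\le i})$ determines $\phi_i$. For $i\notin Z$, the data $(\gamma_1,\beta,y_Z',y'_{<i})$ thus define a table $\mathsf B_i:y_i'\mapsto\phi_i$, and a list by Lemma~\ref{lem:one}.

Call $y_i$ \emph{bad} if some map on it that is not a restriction from the list agrees with $\mathsf B_i$ on a $\sqrt\eps$ fraction of its sub-windows. By Lemma~\ref{lem:one}, bad windows have density at most $\sqrt\eps$. If $y_i$ is not bad and $F_i$ is not a restriction from the list, then $y_i'$ lies in a set of sub-windows of density at most $\sqrt\eps$, determined by the data above and $y$. Apply (R4) once in the order $y_1,y_1',y_2,\dots$ and once with $y$ in the condition, omitting the coordinates in $Z$. Each of the two events occurs for $O(X/\log|\K|)$ indices. Let $I$ be the set of remaining indices outside $Z$, and let $G_i$ be a member of the list that extends $F_i$.

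\emph{Uniqueness.}
We apply Lemma~\ref{lem:unique} twice, with $\mu=\frac12\log|\K|$ and bound $O(X)$, shrinking $I$ each time.
\begin{itemize}
\item Take $z=y'_I$, $O=(\gamma,y',\phi)$, $v=(\gamma,y'_{\bar I})$ and $c=(\gamma_1,\beta,y'_{\bar I})$. Here $H(O|v)-H(O|c)\le H(c|v)\lesssim O(X)$.
\item Take $z=y_I$, $O=(\gamma,y,F)$ and $v=(\gamma,y_{\bar I})$. Let $c$ consist of $\gamma_1$, $\beta$, $y_{\bar I}$ and the position of every $y_i'$ in the coordinates of $y_i$. Here $H(O|v)-H(O|c)\lesssim s+D(z|c)\lesssim O(X)$.
\end{itemize}
Now $G=G_I$ is determined by $(\gamma,y',\phi)$ and by $(\gamma,y,F)$. So $H(G|\gamma,y')\lesssim\ell$ and $H(G|\gamma,y)\lesssim s$.

\emph{The information bound.}
It follows that $D(y|y',\gamma,G)\lesssim\Delta+\ell$ and $D(y'|y,\gamma,G)\lesssim\Delta+s$. Lemma~\ref{lem:spectral}, with $(\gamma,G)$ as the condition, lets us fix a set $Z'$ with
\[\tfrac23|Z'|\log|\K|+D(y'_{\bar Z'}|y'_{Z'},\gamma,G)\lesssim s+\ell+2\Delta.\]
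Thus $|Z'|=O(X/\log|\K|)$. By the chain rule,
\[H(G|\gamma,y'_{Z'})\lesssim H(G|\gamma,y')+D(y'_{\bar Z'}|y'_{Z'},\gamma,G)\lesssim s+2\ell+2\Delta.\]
Remove $Z'$ from $I$.
\end{proof}

\subsection{The Lowest Levels}

Let $\pi^{\uparrow}$ be the tuple of labels at heights $2$ and above.

\begin{lemma}\label{lem:bottom}
Under the hypotheses of Theorem~\ref{thm:flag}, both $H(w|c,\pi^\uparrow,\text{leaf windows})$ and $H(a|c,\pi^\uparrow,\text{points})$ are $\lesssim O(\Delta)$.
\end{lemma}
\begin{proof}
Add an index of $\lesssim\Delta$ bits to $c$, obtaining $c'$, so that $(c',\pi)$ determines $w$ and $a$. For the first bound, take two outcomes that are conditionally independent given $(c',x^\win)$. They have the same $w$, and $D(x^\win,\xi,\tilde\xi|c')\lesssim4\Delta$.

Call leaf $i$ \emph{degenerate} if $\xi(\theta_i)=\tilde\xi(\theta_i)$. For uniform noise these events are $E$-wise independent, each of probability at most $2/|\F|$. So the number $m$ of degenerate leaves satisfies $\min(m,E)(\lambda-1)\lesssim4\Delta$. By the choice of $E$ we may assume $m\le5\Delta/\lambda$, and we fix these leaves.

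At each leaf consider the triple formed by its window and its two points, in the parent's coordinates. The triples with distinct points form one orbit of the affine group, which contains at least half of all triples. At a nondegenerate leaf, the triple is therefore a balanced function of $g_i$ onto this orbit. Given $c'$, $\pi^\uparrow$ and the noise, the maps $g_i$ have deficiency $\lesssim4\Delta$. A degenerate leaf contributes $O(\lambda)$. So the triples have deficiency $\lesssim O(\Delta)$ given $(c',\pi^\uparrow)$.

Let $\gamma=(c',\pi^\uparrow,\text{leaf windows})$, and let $z,\tilde z$ be the two tuples of points. Each of $(\gamma,z)$ and $(\gamma,\tilde z)$ determines $w$. Hence
\[H(w|\gamma)\lesssim H(z|\gamma)+H(\tilde z|\gamma)-H(z,\tilde z|\gamma)\lesssim D(z,\tilde z|\gamma)\lesssim O(\Delta).\]
Removing the index costs $\lesssim\Delta$.

The second bound has the same proof, with $x^\pt$, $\Lambda$ and $a$ in place of $x^\win$, $\xi$ and $w$. A leaf is degenerate if $\Lambda(\theta_i)-\tilde\Lambda(\theta_i)$ is singular. A triple is a point and two windows through it, and the large orbit consists of the triples whose windows meet only at the point.
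\end{proof}

\subsection{Proof of Theorem~\ref{thm:flag}}

Fix numbers $\ell_p$ with $H(a_p|c,V_p)\lesssim\ell_p$ and $\sum_p\ell_p=O(h\Delta)$. Write $O_p=(c,V_p,a_p)$.

For $j=1,\dots,h$ we construct a fixed set $\cS_j$ of nodes of height $j$. Each $v\in\cS_j$ has a \emph{chosen child} $v^-$, and for $j\ge2$ all chosen children have the same type. Each $v$ also has a leaf $i(v)\in\cS$ in its subtree, reached through chosen children, and a map $F_v$ on $y_v$ of degree at most $d_{i(v)}$. Let $\pi^-$ consist of all labels except those of the chosen children of $\cS_j$. We maintain:
\begin{enumerate}
\item[(I)] $H(F|c,\pi^-)\lesssim s_j$, where $s_j=O(h\Delta)$.
\item[(II)] Each observer determines the first component of $F_v$ on $y_{v^-}$. For each flag prover $p=(j',b)$ with $j'\ge j$ who sees $i(v)$, the variable $O_p$ determines $F_v$ on $y_{v^-}$.
\item[(III)] $F_v$ satisfies $\Phi_{i(v)}$ on $y_{v^-}$.
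\end{enumerate}
Removing nodes from $\cS_j$ preserves these properties. For $j=1$ take $\cS_1=\cS$ and $F=w$. Lemma~\ref{lem:bottom} gives (I) with $s_1=O(\Delta)$.

\paragraph{Extending to the whole window.}
We first make (III) hold on all of $y_v$, and likewise (II) for the observers and for the flag provers with $j'>j$. Let $\beta$ be an index for (I).

The labels of the chosen children have deficiency $\lesssim\Delta+s_j$ given $(c,\pi^-,\beta)$, and these data determine $F$ and $\Phi$. By \eqref{eq:finger} and (R4), property (III) extends to $y_v$ for all but $O(h\Delta)/(j\log|\F_j|)$ nodes.

Next consider a flag prover $p$ with $j'>j$. Let $z$ be the labels of the chosen children of those nodes of $\cS_j$ whose leaf he sees. His view consists of $z$ and a function of the other labels, and that function determines the windows $y_v$ of these nodes. Let $v'$ consist of $c$ and that function. Let $c'$ consist of $c$, $\beta$ and all labels except $z$. Then
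\[D(z|c')\lesssim\Delta+s_j,\qquad H(O_p|v')-H(O_p|c')\lesssim\ell_p+D(z|c').\]
Lemma~\ref{lem:unique}, with lists of size one, shows that $O_p$ determines $F_v$ for all but $O(h\Delta)/(j\log|\F_j|)$ of these nodes.

For an observer $O=(v_0,V,b)$, take $v'=(v_0,\pi^-)$ and $c'=(c,\pi^-,\beta)$. Then $H(O|v')-H(O|c')\lesssim\Delta+D(V|c')\lesssim2\Delta+s_j$. The same lemma applies to the first components of the $F_v$.

Remove all exceptional nodes. There are $O(h)$ provers and observers, so by \eqref{eq:cap} we lose a fraction $O(h^2\Delta/(jM\lambda))$ of the nodes at height $j$.

\paragraph{Gluing.}
Let $j<h$. Apply Lemma~\ref{lem:glue} to the pairs $(y_v,y_{v^-})$ for $v\in\cS_j$, each inside the window of the parent of $v$. Let $\gamma$ consist of $c$ and all labels except those of the nodes $v$ and $v^-$. The deficiency hypothesis follows from $D(\pi|c)\lesssim\Delta$. Here $y_v$ ranges over sub-windows rather than all $j$-windows, which costs at most one bit per node.

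Property (I) gives the hypothesis on $F$ with $s=s_j$. For $j=1$, Lemma~\ref{lem:bottom} gives the hypothesis on $\phi$ with $\ell=O(\Delta)$. For $j\ge2$, let $b$ be the type of the chosen children and let $p=(j,b)$. Then $\gamma$ and the windows $y_{v^-}$ determine $(c,V_p)$, so (II) gives the hypothesis with $\ell=\ell_p$.

We lose a fraction $O(h\Delta/(M\lambda))$ of the nodes at height $j$. Each remaining $F_v$ extends to a map $G_v$ on the window of its parent. Keep the remaining nodes of the more common type. Let $\cS_{j+1}$ be the set of their parents, with these nodes as chosen children and the $G_v$ as maps. This last step does not decrease the fraction of surviving nodes.

Properties (II) and (III) at height $j+1$ were established in the extension step. The new $(c,\pi^-)$ determines $\gamma$ and the windows $y_{v^-}$ of all discarded nodes. So Lemma~\ref{lem:glue} gives (I) with $s_{j+1}=s_j+2\ell+2\Delta$. Each flag prover is used for gluing at most once, so $s_j=O(h\Delta)$ for all $j$.

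\paragraph{Conclusion.}
The total fraction lost is
\[\sum_{j\le h}O\Big(\frac{h^2\Delta}{jM\lambda}+\frac{h\Delta}{M\lambda}\Big)=O\Big(\frac{h^2(\log h)\Delta}{M\lambda}\Big),\]
which is less than $|\cS|/M$ when $C_1$ is large. So the root survives the extension step at height $h$, and its map is the required $f$. \qed

\end{document}
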